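# A short proof of the Smith–Sogge estimates, and the endpoint $L^8$ bound for Lipschitz metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an elementary proof of the sharp spectral cluster and square function estimates of Smith and Sogge on compact surfaces with boundary. It covers Dirichlet and Neumann conditions and all exponents, including the critical exponent $q=8$. The proof estimates the integral of the determinant of the stress tensor from above and below. It uses only one bounded derivative of the coefficients, so it also removes the logarithmic loss from the theorem of Koch, Smith and Tataru for Lipschitz metrics.

## 1. Introduction

Let $M$ be a smooth compact surface, with or without boundary. Let $g=(g^{ij})$ be a positive definite metric on $T^*M$, and let $d\mu=\rho\,dx$ be a positive density. We assume only that $g$ and $\rho$ are Lipschitz. Consider
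$$Pu=\rho^{-1}\sum_{i,j}\partial_i\bigl(\rho\,g^{ij}\partial_ju\bigr).$$
Precisely, $-P$ is the self-adjoint operator on $L^2(d\mu)$ defined by the form $\int g(du,d\bar u)\,d\mu$, with form domain $H^1_0(M)$ (Dirichlet) or $H^1(M)$ (Neumann). Put $A=\sqrt{-P}$, $\chi_\lambda=\mathbf 1_{[\lambda,\lambda+1]}(A)$, and
$$
\sigma(q)=\begin{cases}\frac23\bigl(\frac12-\frac1q\bigr),&2\le q\le 8,\\[3pt] \frac12-\frac2q,&8\le q\le\infty.\end{cases}
$$

**Theorem.** *For either boundary condition there is a constant $C=C(M,g,\rho)$ such that, for all $2\le q\le\infty$ and $\lambda\ge0$,*
$$\|\chi_\lambda f\|_{L^q(M)}\le C(1+\lambda)^{\sigma(q)}\|f\|_{L^2(M)},\tag{1}$$
$$\|\cos(tA)f\|_{L^q_xL^2_t(M\times[-1,1])}\le C\|(1+A)^{\sigma(q)}f\|_{L^2(M)}.\tag{2}$$

The function $\cos(tA)f$ solves $\partial_t^2u=Pu$ with data $(f,0)$ and the chosen boundary condition. The norm on the right of (2) is the $H^{\sigma(q)}$ norm defined by the eigenfunctions. For smooth coefficients and $6\le q\le\infty$, (2) is therefore the main theorem of Smith and Sogge [SS, Theorem 1.1]. We do not discuss their partial results in higher dimensions.

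### Previous results

Sogge [So1] proved the sharp cluster bounds on smooth closed manifolds. For surfaces the critical exponent is then $6$. Grieser [G1] observed that the whispering gallery modes of the disc violate those bounds. These modes, together with the usual examples concentrating at a point, show that $\sigma(q)$ cannot be lowered in general. Sup-norm bounds in the presence of a boundary were proved in [G2, So2].

Smith and Sogge [SS] proved (1), and (2) for $q\ge6$, for smooth coefficients. Their proof uses a dyadic decomposition in the angle to the boundary, wave packets, dispersive kernel estimates on slabs, spaces of bounded 2-variation and weighted energy flux estimates. A branching argument handles $q=8$.

For Lipschitz coefficients on closed surfaces, Smith [Sm] proved (1) for $q\le6$ and $q=\infty$. After partial progress in [KST1], Koch, Smith and Tataru [KST2] proved (1) for $q>8$, with a constant depending on $q$. For $6<q\le8$ they proved it with a logarithmic loss, which is $(\log\lambda)^{3/2}$ at $q=8$. Their proof combines wave packets, Strichartz and bilinear estimates, and a combinatorial count of overlapping tubes. I know of no earlier proof of the loss-free $L^8$ bound on general surfaces with boundary other than that of [SS].

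### What is new

1. **The proof.** It uses no parametrix, wave packets, geodesic flow, dispersive estimate or dyadic decomposition. Apart from basic facts about the Fourier transform, Sobolev spaces and eigenfunction expansions, the only result quoted is $H^2$ elliptic regularity.
2. **The Lipschitz endpoint.** For Lipschitz coefficients, the loss-free estimates for $6<q\le8$ are, to my knowledge, new.

### The idea and its sources

The model is the interaction Morawetz method for Schrödinger equations [CKSTT]. In one space dimension that method gives an $L^8$ bound [CHVZ]. In the form due to Planchon–Vega [PV] and Colliander–Grillakis–Tzirakis [CGT], it bounds $\partial_x|u|^2$ in $L^2$.

We prove an analogue for the Helmholtz equation with Lipschitz coefficients. Its stress tensor $T$ has integrable divergence, which leads to an upper bound for $\int\det T$. The main observation is that $\int\det T$ controls $\int|\nabla|u|^2|^2$, up to bounded errors, whenever $\hat u$ is supported in a small disc of fixed radius.

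The energy estimate in Step 1 below is standard and appears in [KST1, §2]. Step 2 is a known div–curl argument; see [TZ, Lemma 4.1], and [Se] for determinant estimates for positive tensors. Reflection across the boundary is used as in [SS]. All of these steps are proved here.

## 2. The main estimate

Fix $K\ge1$. Let $0<h\le1$, and let $a(x)$ be a real symmetric $2\times2$ matrix function on $\mathbb R^2$ with
$$K^{-1}I\le a(x)\le KI,\qquad |a(x)-a(y)|\le Kh|x-y|.\tag{3}$$
Define
$$Qu=\operatorname{div}(a\nabla u)+u,\qquad N(u)=h^{1/2}\|u\|_2+h^{-1/2}\|Qu\|_2 .$$
In Sections 2 and 3, implicit constants depend only on $K$. Functions are complex valued, the dot product is bilinear, and $\|u\|_{H^2}=\|(1-\Delta)u\|_2$.

We use elliptic regularity in the following form. If $u\in H^1(\mathbb R^2)$ and $Qu\in L^2$, then $u\in H^2$ and
$$\|u\|_{H^2}\le C_0\bigl(\|u\|_2+\|Qu\|_2\bigr),\qquad C_0=C_0(K).\tag{4}$$
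This is the interior estimate for Lipschitz coefficients [GT, Theorem 8.8], summed over unit discs, with $\|\nabla u\|_2$ bounded by pairing $Qu$ with $u$. Since $h\le1$, it gives
$$h^{1/2}\|u\|_{H^2}\le C_0N(u).\tag{5}$$

**Lemma.** *There is $\delta=\delta(K)>0$ with the following property. If $u$ is a Schwartz function and $\hat u$ is supported in a disc of radius $\delta$, then*
$$\|u\|_8+\|u\|_\infty\lesssim N(u).$$

**Proof.** Assume $K\delta^2\le\frac12$. We will decrease $\delta$ once more, in Step 3. No implicit constant depends on $\delta$.

Rotations preserve (3), so we may suppose that the disc is centred on the $\xi_1$-axis. Then $|\xi_2|\le\delta$ on the support of $\hat u$. Put $F=Qu$ and normalize $N(u)=1$. By (5),
$$\|u\|_2+\|\nabla u\|_2\lesssim h^{-1/2},\qquad \|F\|_2\le h^{1/2}.\tag{6}$$

Define the density $m$, the Lagrangian $\ell$ and the stress tensor $T$ by
$$m=|u|^2,\qquad \ell=a\nabla u\cdot\nabla\bar u-m,\qquad T=2aS-\ell I,$$
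where $S_{ij}=\operatorname{Re}(\partial_iu\,\partial_j\bar u)$. These quantities are real and Lipschitz. They and their first derivatives decay rapidly, which justifies the integrations by parts below.

Since $\operatorname{div}(a\nabla u)=F-u$, the product rule gives
$$
\begin{aligned}
\sum_i\partial_i(2aS)_{ij}&=2\operatorname{Re}(F\,\partial_j\bar u)-\partial_jm+2\operatorname{Re}(a\nabla u\cdot\nabla\partial_j\bar u),\\
\partial_j\ell&=(\partial_ja)\nabla u\cdot\nabla\bar u-\partial_jm+2\operatorname{Re}(a\nabla u\cdot\nabla\partial_j\bar u).
\end{aligned}
$$
Subtracting, we obtain for $j=1,2$
$$\partial_1T_{1j}+\partial_2T_{2j}=r_j,\qquad r_j=2\operatorname{Re}(F\,\partial_j\bar u)-(\partial_ja)\nabla u\cdot\nabla\bar u.\tag{7}$$
By (3) and (6),
$$\|r_j\|_1\lesssim\|F\|_2\|\nabla u\|_2+h\|\nabla u\|_2^2\lesssim1.\tag{8}$$

**Step 1. Energy on vertical lines.** The mixed terms cancel in $T_{11}$, leaving
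$$T_{11}=a_{11}|\partial_1u|^2-a_{22}|\partial_2u|^2+|u|^2.$$
On each line $x_1=s$, Plancherel's theorem in $x_2$ gives
$$\int|\partial_2u|^2\,dx_2\le\delta^2\int|u|^2\,dx_2 .$$
Use this with $K\delta^2\le\frac12$, and then integrate (7) with $j=1$ over $\{x_1<s\}$:
$$\int_{x_1=s}\Bigl(K^{-1}|\partial_1u|^2+\tfrac12|u|^2\Bigr)dx_2\le\int_{x_1=s}T_{11}\,dx_2=\int_{x_1<s}r_1\,dx\lesssim1.$$
Since $|T|\lesssim|u|^2+|\nabla u|^2$, the last two displays imply
$$\sup_{x_1}\int\bigl(|u|^2+|\nabla u|^2+|T|\bigr)\,dx_2\lesssim1.\tag{9}$$
On each vertical line, $|u|^2\le2\int|u|\,|\partial_2u|\,dx_2$. Hence
$$\|u\|_\infty\lesssim1.\tag{10}$$

**Step 2. An upper bound for $\int\det T$.** Set
$$\Phi(x)=\int_{-\infty}^{x_2}T_{11}(x_1,s)\,ds,\qquad R(x)=\int_{-\infty}^{x_2}r_1(x_1,s)\,ds.$$
The function $\Phi$ is Lipschitz, and $\|\Phi\|_\infty\lesssim1$ by (9). By (7) with $j=1$,
$$\partial_1\Phi=R-T_{21},\qquad\partial_2\Phi=T_{11}.$$
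Multiply (7) with $j=2$ by $\Phi$ and integrate by parts over $\mathbb R^2$:
$$-\int\Phi\,r_2=\int\bigl(T_{12}\,\partial_1\Phi+T_{22}\,\partial_2\Phi\bigr)=\int\det T+\int R\,T_{12}.$$
Since $\int\sup_{x_2}|R|\,dx_1\le\|r_1\|_1$, estimates (8) and (9) give
$$\Bigl|\int\det T\Bigr|\le\|\Phi\|_\infty\|r_2\|_1+\|r_1\|_1\,\sup_{x_1}\int|T_{12}|\,dx_2\lesssim1.\tag{11}$$

**Step 3. The determinant controls $\nabla m$.** The matrix $S$ is positive semidefinite, because $Sv\cdot v=|v\cdot\nabla u|^2$ for $v\in\mathbb R^2$. Also $\operatorname{tr}(aS)=\ell+m$. Therefore, pointwise,
$$\det T=4\det a\,\det S-2\ell(\ell+m)+\ell^2\ \ge\ -2\ell m-\ell^2.\tag{12}$$
Differentiating $\nabla m=2\operatorname{Re}(\bar u\nabla u)$ and using the equation gives
$$2\ell=\operatorname{div}(a\nabla m)-2\operatorname{Re}(F\bar u).\tag{13}$$
Multiply (13) by $-m$ and integrate:
$$-2\int\ell m=\int a\nabla m\cdot\nabla m+2\int m\operatorname{Re}(F\bar u).$$
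The last term has absolute value at most $2\|u\|_\infty^2\|F\|_2\|u\|_2\lesssim1$, by (6) and (10). Thus (11) and (12) yield
$$\|\nabla m\|_2^2\lesssim1+\|\ell\|_2^2.\tag{14}$$

The Fourier transform of $m=u\bar u$ is supported in the disc of radius $2\delta$ about the origin. Hence $\|\nabla^2m\|_2\le2\delta\|\nabla m\|_2$. Now (13), (3), (6) and (10) give
$$\|\ell\|_2\lesssim\|\nabla^2m\|_2+\|u\|_\infty\bigl(h\|\nabla u\|_2+\|F\|_2\bigr)\lesssim\delta\|\nabla m\|_2+1.$$
Inserting this in (14), we get $\|\nabla m\|_2^2\lesssim1+\delta^2\|\nabla m\|_2^2$. The norm is finite because $u$ is Schwartz. We fix $\delta=\delta(K)$ small enough to absorb the last term, and conclude that
$$\|\nabla m\|_2\lesssim1.\tag{15}$$

**Step 4. The $L^8$ bound.** On each vertical line, the fundamental theorem of calculus and Cauchy–Schwarz give
$$\sup_{x_2}m^3\le\Bigl(\frac32\int m^{1/2}|\partial_2m|\,dx_2\Bigr)^2\le\frac94\int m\,dx_2\int|\partial_2m|^2\,dx_2.$$
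Multiply by $\int m\,dx_2$ and integrate in $x_1$. By (9) and (15),
$$\|u\|_8^8=\int m^4\le\frac94\Bigl(\sup_{x_1}\int m\,dx_2\Bigr)^2\|\partial_2m\|_2^2\lesssim1.$$
Together with (10), this proves the Lemma. ∎

## 3. Removing the condition on the Fourier support

**Proposition.** *Assume (3). If $u\in H^1(\mathbb R^2)$ and $Qu\in L^2$, then*
$$\|u\|_8+\|u\|_\infty\lesssim N(u).$$

**Proof.** By (4), $u\in H^2$. Both sides of the inequality are continuous on $H^2$, so we may assume that $u$ is Schwartz.

Let $\beta\in C_c^\infty(\mathbb R^2)$, and let $k$ be the convolution kernel of the Fourier multiplier $\beta(D)$. The commutator $[a_{ij},\beta(D)]$ has kernel $(a_{ij}(x)-a_{ij}(y))k(x-y)$. By Young's inequality, its norm on $L^2$ is at most $Kh\int|x|\,|k(x)|\,dx$. Moreover $|\partial_ia_{ij}|\le Kh$, and
$$[Q,\beta(D)]u=\sum_{i,j}[a_{ij},\beta(D)]\,\partial_i\partial_ju+\sum_{i,j}[(\partial_ia_{ij}),\beta(D)]\,\partial_ju.$$
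It follows that $\|[Q,\beta(D)]u\|_2\le C_{\beta,K}\,h\|u\|_{H^2}$. By (5),
$$N(\beta(D)u)\le C'_{\beta,K}\,N(u).\tag{16}$$

Choose $\beta_1,\dots,\beta_J\in C_c^\infty$, each supported in a disc of radius $\delta$, whose sum is $1$ on $\{|\xi|^2\le2C_0\}$. This choice depends only on $K$. The Lemma and (16) give the required bound for each $\beta_j(D)u$.

The remainder $w=u-\sum_j\beta_j(D)u$ satisfies $N(w)\lesssim N(u)$, by (16). Its Fourier transform vanishes for $|\xi|^2\le2C_0$, so $C_0\|w\|_2\le\frac12\|w\|_{H^2}$. Sobolev embedding and (4) now give
$$\|w\|_8+\|w\|_\infty\lesssim\|w\|_{H^2}\le2C_0\|Qw\|_2\le2C_0N(w)\lesssim N(u).$$
Adding the $J+1$ pieces completes the proof. ∎

## 4. Proof of the Theorem

Implicit constants now depend only on $(M,g,\rho)$.

### The cluster estimate (1)

Let $u=\chi_\lambda u$ with $\|u\|_2=1$. Put $h=(1+\lambda)^{-1}$ and $G=(P+h^{-2})u$. By the spectral theorem,
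$$\|u\|_{H^1(M)}+\|G\|_{L^2(M)}\lesssim h^{-1}.\tag{17}$$
It suffices to prove
$$\|u\|_{L^q(M)}\lesssim h^{2/q-1/2}\qquad\text{for } q=8 \text{ and } q=\infty.\tag{18}$$
Indeed, $\sigma(2)=0$, and $\sigma$ is affine in $1/q$ on each of the ranges $[2,8]$ and $[8,\infty]$. Hölder's inequality then gives (1), uniformly in $q$. By compactness, it is enough to prove (18) on a fixed neighbourhood of each point of $M$.

**Reflection.** Near a boundary point take coordinates $y$, centred at that point, in which $M=\{y_2\ge0\}$. Let $b(s)=(g^{12}/g^{22})(s,0)$ and set
$$x_1=y_1-\int_{y_1}^{y_1+y_2}b(s)\,ds,\qquad x_2=y_2.$$
This is a $C^{1,1}$ change of coordinates near $0$, so $g$ and $\rho$ remain Lipschitz. On the boundary we have $dx_1=dy_1-b\,dy_2$, and hence $g(dx_1,dx_2)=0$. Thus $g^{12}(x_1,0)=0$ in the new coordinates.

Extend $\rho$, $g^{11}$ and $g^{22}$ evenly in $x_2$, and extend $g^{12}$ oddly. The extended coefficients are Lipschitz on a small disc $B$ about $0$, and $g$ is uniformly positive definite there. Extend $u$ and $G$ oddly in the Dirichlet case and evenly in the Neumann case. Then $u\in H^1(B)$, and
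$$\int_B\bigl(g\nabla u\cdot\nabla\varphi+(G-h^{-2}u)\varphi\bigr)\rho\,dx=0\qquad\text{for all }\varphi\in H^1_0(B).\tag{19}$$
To check this, split $\varphi$ into its even and odd parts in $x_2$. For the part with parity opposite to that of $u$, the integrand is odd. For the other part, the integrand is even and the restriction of the test function to $M$ lies in the form domain. The integral then vanishes by the definition of $P$.

Near an interior point, (19) holds directly in a coordinate disc $B$. From here on the two cases are the same.

**Localization and scaling.** Replacing $\varphi$ by $\varphi/\rho$ in (19) gives
$$\operatorname{div}(g\nabla u)+h^{-2}u=G-\rho^{-1}g\nabla\rho\cdot\nabla u\qquad\text{in }B.$$
Choose $\psi\in C_c^\infty(B)$ equal to $1$ near $0$, and put $v=\psi u$. Replace $g$ by $\eta g+(1-\eta)I$, where $\eta\in C_c^\infty(B)$, $0\le\eta\le1$, and $\eta=1$ near the support of $\psi$. Then $g$ is bounded, Lipschitz and uniformly positive definite on $\mathbb R^2$. The product rule and (17) give
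$$\|v\|_2\lesssim1,\qquad\|\operatorname{div}(g\nabla v)+h^{-2}v\|_2\lesssim h^{-1}.$$

Now set $a(x)=g(hx)$ and $U(x)=v(hx)$. Condition (3) holds with $K$ independent of $h$, and
$$QU(x)=h^2\bigl(\operatorname{div}(g\nabla v)+h^{-2}v\bigr)(hx).$$
Thus $\|U\|_2\lesssim h^{-1}$ and $\|QU\|_2\lesssim1$, so that $N(U)\lesssim h^{-1/2}$. By the Proposition,
$$\|v\|_q=h^{2/q}\|U\|_q\lesssim h^{2/q-1/2}\qquad(q=8,\infty).$$
This proves (18), and hence (1).

### The square function estimate (2)

The deduction of (2) from (1) is standard. By density we may take $f$ to be a finite sum of eigenfunctions. By the symmetry $t\mapsto-t$, it suffices to estimate $e^{itA}f$. For integers $k,n\ge0$ put
$$f_k=\mathbf 1_{[k,k+1)}(A)f,\qquad f_{k,n}=(A-k)^nf_k.$$
Then $\chi_kf_{k,n}=f_{k,n}$ and $\|f_{k,n}\|_2\le\|f_k\|_2$. Expanding $e^{it(A-k)}$ in a power series gives
$$e^{itA}f=\sum_{n\ge0}\frac{(it)^n}{n!}\sum_{k\ge0}e^{ikt}f_{k,n}.$$
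We apply in turn the bound $|t|\le1$, Parseval's identity on $[-\pi,\pi]$, the triangle inequality in $L^{q/2}$, and (1):
$$
\begin{aligned}
\|e^{itA}f\|_{L^q_xL^2_t(M\times[-1,1])}
&\le\sum_n\frac{\sqrt{2\pi}}{n!}\Bigl\|\Bigl(\sum_k|f_{k,n}|^2\Bigr)^{1/2}\Bigr\|_q\\
&\le\sum_n\frac{\sqrt{2\pi}}{n!}\Bigl(\sum_k\|f_{k,n}\|_q^2\Bigr)^{1/2}\\
&\lesssim\Bigl(\sum_k(1+k)^{2\sigma(q)}\|f_k\|_2^2\Bigr)^{1/2}
\le\|(1+A)^{\sigma(q)}f\|_2 .
\end{aligned}
$$
This holds uniformly for $2\le q\le\infty$, and the Theorem is proved. ∎
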